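\documentclass[a4paper,envcountsame,runningheads]{llncs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\let\doendproof\endproof
\renewcommand\endproof{~\hfill\qed\doendproof}
\spnewtheorem*{remark*}{Remark}{\bfseries}{\itshape}
\newcommand{\Query}{\textsc{Query}}

\title{Almost-Linear Graph Reconstruction in Polylogarithmically Many Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Graph Reconstruction in Polylogarithmically Many Rounds}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Can a hidden graph be recovered from few distance queries, asked in few parallel rounds?
For connected $n$-vertex graphs of bounded degree, the best published bounds are
$n^{4/3+o(1)}$ queries with unrestricted adaptivity, and $\tilde O(n^{3/2})$ queries in
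$O(\log n)$ rounds. We show that, for every fixed $\varepsilon>0$, a randomized
polynomial-time algorithm reconstructs any such graph with $O(n^{1+\varepsilon})$ queries in
$(\log n)^{O(1/\varepsilon)}$ rounds, whatever its diameter.
For graphs of arbitrary maximum degree $\Delta$, we give an algorithm with
$\tilde O(n^{3/2}+\Delta^2n)$ queries. With a simple lower bound, this determines the query
complexity up to logarithmic factors for all $\Delta\ge n^{1/4}$.
Finally, we show that $n\cdot 2^{O(\sqrt{\log n\log\Delta})}$ queries verify a given graph,
which sharpens a bound of Kannan, Mathieu, and Zhou.
\end{abstract}

\section{Introduction}

Can a hidden graph be recovered from few distance queries, asked in few parallel rounds?
Both resources matter when a network is mapped by probing it. The number of probes is the load
placed on the network. Since many hosts can probe at once, the duration of the measurement
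depends on how often we must wait for answers before choosing the next probes.

Mathieu and Zhou~\cite{MZ13} reconstruct graphs of bounded degree with $\tilde O(n^{3/2})$
distance queries. Kannan, Mathieu, and Zhou~\cite{KMZ15,KMZ18} reach $n^{1+o(1)}$ queries for
two easier tasks: verifying a given graph, and reconstructing from an oracle that returns whole
shortest paths. They ask whether distances alone allow reconstruction with a near-linear number
of queries. Buraczewski and Gawrychowski~\cite{BG26} recently lowered the upper bound to
$n^{4/3+o(1)}$. Bounds of $\tilde O(n)$ are known for special families, including chordal
graphs~\cite{KMZ15}, graphs of bounded treelength~\cite{BG24}, and random regular
graphs~\cite{MZ23}. Already for trees, $\Omega(n\log n)$ queries are needed~\cite{BG25}.

Parallel algorithms have been studied for trees by Afshar et al.~\cite{AGMO20}, with other
oracles, and for general graphs of bounded degree by Mathieu and Zhou~\cite{MZ23}. The latter
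use $\tilde O(n^{5/3})$ queries in two rounds, and observe that the $\tilde O(n^{3/2})$
algorithm runs in $O(\log n)$ rounds.

In the worst-case bounds above for reconstruction from distances, the maximum degree enters as
a multiplicative factor. Sharper results for large degree are available for random
graphs~\cite{Bas24,KZ25}.

\subsection{The Problem}

The hidden graph $G=(V,E)$ is connected, undirected, and unweighted. We know the set $V$, of
size $n$, and an upper bound $\Delta\ge2$ on the degrees. A \emph{distance query} on a pair of
vertices returns their distance, and a \emph{shortest path query} returns one shortest path
between them. In \emph{reconstruction}, we must output $E$. In \emph{verification}, we also
receive a connected graph $\hat G$ on $V$ of maximum degree at most $\Delta$, and must decide
whether $G=\hat G$.

A \emph{round} is a batch of queries that depends only on the answers from earlier rounds and
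on random bits. We count queries and rounds. The computation between rounds takes polynomial
time in all our algorithms. The notation $\tilde O$ hides powers of $\log n$, and never hides
$\Delta$.

\begin{table}[t]
\centering
\caption{Bounds for distance queries. Those proved here carry a theorem number.}
\begin{tabular}{|l|l|l|l|}
\hline
\emph{Objective} & \emph{Queries} & \emph{Rounds} & \emph{Source}\\
\hline
reconstruction, $\Delta=O(1)$ & $\tilde O(n^{5/3})$ & $2$ & \cite{MZ23}\\
 & $\tilde O(n^{3/2})$ & $O(\log n)$ & \cite{MZ13}\\
 & $n^{4/3+o(1)}$ & & \cite{BG26}\\
 & \boldmath$O(n^{1+\varepsilon})$ & \boldmath$(\log n)^{O(1/\varepsilon)}$ & Thm~\ref{thm:main}\\
\hline
reconstruction, $4\le\Delta\le\sqrt n$ & \boldmath$\tilde O(n^{3/2}+\Delta^2n)$ & & Thm~\ref{thm:degree}\\
 & \boldmath$\Omega(\Delta^2n)$ & any & Thm~\ref{thm:lower}\\
\hline
verification & $n2^{O(\sqrt{\log n(\log\log n+\log\Delta)})}$ & $1$ & \cite{KMZ15}\\
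 & \boldmath$n2^{O(\sqrt{\log n\log\Delta})}$ & $1$ & Thm~\ref{thm:verify}\\
\hline
\end{tabular}
\end{table}

\subsection{Our Results}

\subsubsection{Reconstruction.}

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon\in(0,1)$, there is a randomized algorithm
(Algorithm~\ref{alg:ball}) that reconstructs $G$ with probability at least $1-n^{-2}$, using
$n^{1+\varepsilon}\Delta^{O(\log\log n)}$ distance queries in
$O\big((\log n)^{8/\varepsilon+3}\big)$ rounds. The hidden constants depend only on
$\varepsilon$.
\end{theorem}

For bounded or polylogarithmic $\Delta$, the second factor is $n^{o(1)}$. Halving
$\varepsilon$ then gives $O(n^{1+\varepsilon})$ queries. Letting $\varepsilon$ tend to $0$
slowly gives $n^{1+o(1)}$ queries in $(\log n)^{f(n)}$ rounds, for any $f$ tending to infinity.

As in~\cite{BG26,KMZ15}, we split a vertex set $U$ recursively, using its distances to a few
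well-chosen vertices. These vertices may be far from $U$, and in an unknown graph we cannot
afford to search for them. We therefore search only inside a ball $B(a,j)$ that is already
reconstructed, and we minimize the median distance to $U$ plus $(1-\eta)$ times the distance to
$a$. Either outcome of this search is useful. A local minimum in the interior splits $U$. A
search that reaches the boundary has found a vertex close to a constant fraction of $U$. In
this way we confine the unknown edges just outside the ball to sets of small diameter. That is
enough to list small balls there, reconstruct them recursively, and increase $j$.

Done naively, the search and the listing each take a number of rounds proportional to the
diameter. Sections~\ref{sec:search} and~\ref{sec:shortcut} reduce both to polylogarithmically
many rounds.

\begin{theorem}\label{thm:degree}
There is a randomized algorithm (Algorithm~\ref{alg:degree}) that always reconstructs $G$ and
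uses $\tilde O(n^{3/2}+\Delta^2n)$ distance queries in expectation.
\end{theorem}

This algorithm starts from the Voronoi cells of~\cite{MZ13}. It moves each center until its
cell is nearly as large as those of the adjacent vertices, which bounds the overlap of the
subcells.

\begin{theorem}\label{thm:lower}
Let $4\le\Delta\le\sqrt n$. Reconstruction and verification with success probability $2/3$ both
require $\Omega(\Delta^2n)$ queries, of either type.
\end{theorem}

Thus all four problems have complexity $\tilde\Theta(\min\{\Delta^2n,n^2\})$ when
$\Delta\ge n^{1/4}$. In particular, $n^{2-\Omega(1)}$ queries suffice exactly when
$\Delta\le n^{1/2-\Omega(1)}$.

\subsubsection{Verification.}

\begin{theorem}\label{thm:verify}
For every integer $k\ge1$, a deterministic algorithm verifies $\hat G$ with one round of
$O\big((\Delta+1)^{k+2}n^{1+1/k}\big)$ distance queries. For a suitable $k$, this is
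$n\cdot2^{O(\sqrt{\log n\log\Delta})}$.
\end{theorem}

This removes the $\log\log n$ from the exponent in~\cite{KMZ15}.

We do not decide whether $\tilde O(n)$ queries suffice for bounded degree, nor whether the
exponent of $\log n$ in Theorem~\ref{thm:main} can be made independent of $\varepsilon$.

\section{Notation and Preliminaries}

We write $\delta$ for the distance in $G$, and $\delta_H$ for the distance in another graph
$H$. For real $r\ge0$, let $B(v,r)=\{u:\delta(u,v)\le r\}$, and let $N(v)=B(v,1)$. Note that
$|B(v,r)|\le\Delta^{r+1}$. The \emph{length} of a pair $\{u,v\}$ is $\delta(u,v)$, also when
the pair is an edge of an auxiliary graph. The instruction $\Query(S,T)$ asks for all distances
between $S$ and $T$ in one round. Logarithms are binary, and $n$ is large.

We use a region-growing lemma in the style of Seymour~\cite{Sey95}. Indyk~\cite{Ind01} uses the
same potential for near neighbor search in $\ell_\infty$.

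\begin{lemma}\label{lem:grow}
Let $h\ge1$ be an integer and $q=h(\lceil\log\log n\rceil+2)$. Let $\Gamma$ be a known graph on
a set $U$, with $|U|\le n$, in which every ball of radius $q$ has at most $3|U|/4$ vertices.
Then we can compute sets $U_1,U_2,\ldots$ of size at most $3|U|/4$, such that every edge of
$\Gamma$ lies inside some $U_i$ and $\sum_i|U_i|^{1+1/h}\le|U|^{1+1/h}$.
\end{lemma}

\begin{proof}
Pick a vertex of the remaining graph, and let $B_i$ be its ball of radius $i$ in that graph.
Some $i<q$ satisfies $|B_{i+1}|^{1+1/h}\le|B_i|\cdot|U|^{1/h}$. Otherwise the numbers
$x_i=\log(|U|/|B_i|)$ satisfy $(1+1/h)x_{i+1}<x_i$ for all $i<q$. Then
$x_q<2^{-q/h}\log n\le1/4<\log(4/3)$, a contradiction. Output $B_{i+1}$, delete $B_i$, and
repeat. An edge is covered when its first endpoint is deleted. The deleted sets partition $U$,
which gives the bound on the sum.
\end{proof}

For Theorem~\ref{thm:degree} we need the center selection of Thorup and Zwick~\cite{TZ01}, in
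its version for distance queries. Its bounds do not involve $\Delta$.

\begin{lemma}[\cite{MZ13}; Lemma~2.3 of~\cite{KMZ18}]\label{lem:centers}
For every $s\in[1,n]$, there is a randomized algorithm that, with probability at least $1/4$,
uses $\tilde O(sn)$ distance queries and returns a set $A$ of size $\tilde O(s)$ such that
$|\{v:\delta(w,v)<\delta(A,v)\}|=O(n/s)$ for every $w\in V$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}

Let $h=\lceil4/\varepsilon\rceil$. Hidden constants in this section may depend on $h$. We fix
the constants
\[
\Lambda=8\cdot10^h,\qquad C=40\Lambda+1,\qquad m=h^2,\qquad \eta=C^{-m}/4 .
\]
With $q$ as in Lemma~\ref{lem:grow}, we also set
\[
K=\lceil n^{1/h}\rceil,\qquad L=2\lceil50\ln n\rceil+1,\qquad
r=\lceil4q/\eta\rceil=O(\log\log n).
\]
We write $O^*(x)$ for $x\cdot\Delta^{O(\log\log n)}$. This absorbs every fixed power of
$\log n$.

For each random sample below, we state a property that fails with probability at most $n^{-5}$,
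conditionally on the past. We analyze the algorithm assuming that all these properties hold,
and bound the total failure probability at the end.

\subsection{Subroutine: Finding a Local Minimum}\label{sec:search}

Let $H$ be a known connected graph with at most $n$ vertices and maximum degree at most
$\Delta$. Some of its vertices are marked as \emph{exits}. Let $\Phi$ be a function on its
vertices that is $2$-Lipschitz for $\delta_H$, and that we can evaluate in batches. A
\emph{witness} for $w$ is a vertex $w'$ with
\[
\delta_H(w,w')\le r\qquad\text{and}\qquad\Phi(w')\le\Phi(w)-\eta r/2 .
\]
A vertex is \emph{stable} if it is an exit or has no witness.

\begin{lemma}\label{lem:search}
Given a vertex $a$, we can find a stable vertex $w$ with $\Phi(w)\le\Phi(a)$ using $O^*(K)$
evaluations in $O(\log^hn)$ rounds.
\end{lemma}

Like Aldous~\cite{Ald83}, we start from the best vertex $p$ of a random sample, so that few
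vertices are better than $p$. Local search for arbitrary functions is much more
expensive~\cite{Ald83,BL22}. Here the Lipschitz condition helps: after we improve on $p$ by
$g$, a whole ball of radius $g/4$ is better than $p$. That ball is therefore small, and we can
recurse in it.

\begin{algorithm}[t]
\caption{Finding a Stable Vertex ($\lambda=\eta/(4h)$)}\label{alg:descend}
\begin{algorithmic}[1]
\Function{Descend}{$F,w,X$}
  \State $p\gets$ a minimizer of $F$ among $w$ and $KL$ uniform samples from $X$
  \State $x\gets p$
  \While{$x\in X$ and $x$ is not stable}
    \State $x\gets$ a witness for $x$
    \State $g\gets F(p)-F(x)$;\quad $X'\gets\{y:\delta_H(x,y)\le g/4\}$
    \If{$X'\not\subseteq X$} \textbf{return} any vertex of $X'\setminus X$ \EndIf
    \State $x\gets\textsc{Descend}\big(F+\lambda\,\delta_H(x,\cdot),\,x,\,X'\big)$
  \EndWhile
  \State \textbf{return} $x$
\EndFunction
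\end{algorithmic}
\end{algorithm}

\begin{proof}
We call $\textsc{Descend}(\Phi,a,V(H))$, see Algorithm~\ref{alg:descend}. Stability and
witnesses always refer to $\Phi$. We require each sample to contain one of the
$\lceil|X|/K\rceil$ vertices of $X$ with the smallest values of $F$, ties being broken in a
fixed way. This fails with probability at most $e^{-L}$. When it holds, the set
$Y=\{y\in X:F(y)<F(p)\}$ has fewer than $|X|/K$ elements.

Consider a call at depth $i<h$. The function $F-\Phi$ is $i\lambda$-Lipschitz, and
$i\lambda\le\eta/4$. So $F$ is $3$-Lipschitz, and moving to a witness decreases $F$ by at least
$\eta r/4$. We show that the call returns a vertex $x$ with $F(x)\le F(w)$ that is stable or
lies outside $X$. We may assume this for its subcalls, which finish earlier.

The value $F(x)$ never increases during the loop, so $g\ge\eta r/4$. Every $y\in X'$ has
$F(y)\le F(x)+3g/4<F(p)\le F(w)$. Hence both \textbf{return} statements give a valid output.
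Moreover, $X'\subseteq Y$ whenever we recurse, so $1\le|X'|<|X|/K$. Since $K^h\ge n$, no call
has depth $h$. At depth $0$ there is no vertex outside $X$, so the final output is stable.

It remains to count iterations. Suppose that a subcall started at $x$ returns a vertex $x^*$
that is not stable. Then $\delta_H(x,x^*)>g/4$, and so
\[
F(x^*)\le F(x)-\lambda\,\delta_H(x,x^*)\le F(x)-\lambda g/4 .
\]
Thus $g$ grows by a factor of at least $1+\lambda/4$ from one iteration to the next. Since
$g\le3n$, each call has $O(\log n)$ iterations. In total there are $O(\log^hn)$ calls and
iterations. Each takes $O(1)$ rounds and $O(KL+\Delta^{r+1})$ evaluations.
\end{proof}

\subsection{Subroutine: Confining the Edges near a Known Ball}

The next lemma is the heart of the proof. The diameter of $W$ may exceed $2j$, and yet the
lemma leaves only candidate edges of length $O(\rho)$, where $\rho$ can be as small as
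$\eta j$.

\begin{lemma}\label{lem:confine}
Let $\rho\ge\max\{\eta j,r\}$. Suppose that we know the graph $G[B(a,j)]$ and the set
$W=B(a,j+\rho)$. With $O^*(K^2|W|)$ queries in $O(\log^{h+1}n)$ rounds, we can compute a graph
$J$ on $W$ that contains $G[W]$ and whose edges have length at most $8\rho$.
\end{lemma}

\begin{algorithm}[t]
\caption{Confining the Edges of $G[U]$}\label{alg:confine}
\begin{algorithmic}[1]
\Procedure{Confine}{$U$}
  \If{$|U|\le1$} \textbf{return} \EndIf
  \State $Z\gets$ a multiset of $L$ uniform samples from $U$
  \State let $f(x)$ be the median of $(\delta(x,z))_{z\in Z}$, and
         $\Phi(x)=f(x)+(1-\eta)\,\delta(a,x)$
  \State $w\gets$ a stable vertex with $\Phi(w)\le\Phi(a)$ \Comment{Lemma~\ref{lem:search}}
  \If{$f(w)\le3\rho$}
    \State $\Query(w,U)$
    \State add to $J$ all pairs inside $U\cap B(w,3\rho+1)$
    \State $\textsc{Confine}(U\setminus B(w,3\rho))$
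  \Else
    \State $\Query(B(w,r),U)$
    \State $\Gamma\gets\{\{u,v\}\subseteq U:|\delta(x,u)-\delta(x,v)|\le1
           \text{ for all }x\in B(w,r)\}$
    \For{each set $U_i$ given by Lemma~\ref{lem:grow}, in parallel}
      $\textsc{Confine}(U_i)$
    \EndFor
  \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}
We call $\textsc{Confine}(W)$, see Algorithm~\ref{alg:confine}. The search runs in
$H=G[B(a,j)]$, and its exits are the vertices $x$ with $\delta(a,x)>j-r$. A median of
$1$-Lipschitz functions is $1$-Lipschitz, so $\Phi$ is $2$-Lipschitz. One evaluation costs $L$
queries.

For $w\in V$ and $u\in U$, let
\[
T(w,u)=\{v\in U:|\delta(x,u)-\delta(x,v)|\le q\text{ for all }x\in B(w,r)\}.
\]
There are at most $n^2+n$ sets of the form $T(w,u)$ or $U\cap B(w,3\rho)$, and they do not
depend on $Z$. We require that, for each of them, its density in $Z$ and its density in $U$
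differ by less than $1/4$. By Hoeffding's inequality, this fails with probability at most
$2(n^2+n)e^{-L/8}\le n^{-5}$.

\emph{Case 1: $f(w)\le3\rho$.} The ball $B(w,3\rho)$ contains half of $Z$, hence a quarter of
$U$. Every edge of $G[U]$ that meets this ball is added to $J$, and the other edges are passed
to the subcall. The added pairs have length at most $6\rho+2\le8\rho$.

\emph{Case 2: $f(w)>3\rho$.} We have $\Phi(w)\le\Phi(a)=f(a)\le j+\rho$. If $w$ were an exit,
then
\[
f(w)\le j+\rho-(1-\eta)(j-r)\le\rho+\eta j+r\le3\rho .
\]
So $w$ is not an exit. It has no witness, and $B(w,r)$ equals the ball of radius $r$ around $w$
in $H$, which we know. By the triangle inequality, $\Gamma$ contains $G[U]$.

We check the hypothesis of Lemma~\ref{lem:grow}. The ball of radius $q$ around $u$ in $\Gamma$
lies in $T(w,u)$. Suppose that $|T(w,u)|>3|U|/4$. Then $T(w,u)$ contains a majority of $Z$, so
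\[
|f(x)-\delta(x,u)|\le q\qquad\text{for all }x\in B(w,r).
\]
In particular, $\delta(w,u)\ge3\rho-q\ge r$. Let $w'$ be the vertex at distance $r$ from $w$ on
a shortest path to $u$. Then $f(w')\le f(w)-r+2q$, and
\[
\Phi(w')\le\Phi(w)-r+2q+(1-\eta)r\le\Phi(w)-\eta r/2 .
\]
So $w'$ is a witness for $w$, a contradiction.

In both cases, each edge of $G[U]$ is added to $J$ or passed to a subcall. The sets shrink by a
factor of $3/4$, and the sum of $|U|^{1+1/h}$ does not increase from one depth to the next.
Hence there are $O(\log n)$ depths, and the sets at each depth have total size at most $K|W|$.
Apart from its subcalls, a call uses $O^*(K+|U|)$ queries and $O(\log^hn)$ rounds.
\end{proof}

\subsection{Subroutine: Listing Small Balls}\label{sec:shortcut}

A breadth-first search in $J$ would list a ball around $v$, if we discarded the vertices that
turn out to be too far from $v$. To save rounds, we instead shortcut $J$ once for all $v$. We
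combine truncated path doubling with contraction onto a hitting set, as in parallel algorithms
for approximate shortest paths~\cite{ASZ20,Coh00}. The oracle tests every shortcut, so errors
do not accumulate during the doubling.

Call a walk \emph{$\sigma$-narrow} if any two of its vertices are at distance at most $\sigma$
in $G$.

\begin{lemma}\label{lem:shortcut}
Let $1\le t\le h$. Let $J$ be a known graph on a set $W\subseteq V$, with $|W|\le K^t$, whose
edges have length at most $\sigma$. With $O^*(K^2|W|)$ queries in $O(\log n)$ rounds, we can
compute a graph $J^*$ on $W$ whose edges have length at most $10^t\sigma$, and in which the
ends of every $\sigma$-narrow walk of $J$ are equal or adjacent.
\end{lemma}

\begin{proof}
Let $k=\lceil K(1+\ln n)\rceil$. Each $x\in W$ keeps a list $M(x)\subseteq B(x,\sigma)$, which
initially holds $x$ and its neighbors in $J$. Call $x$ \emph{crowded} once $|M(x)|\ge k$. We
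perform $\lceil\log n\rceil$ rounds. In each round, every $x$ that is not crowded queries its
distance to all of $M(y)$, for every $y\in M(x)$ that is not crowded. It adds to $M(x)$ the
vertices found within distance $\sigma$. A round takes at most $k^2|W|$ queries.

After $i$ rounds the following holds: \emph{for every $\sigma$-narrow walk from $x$ with at
most $2^i$ edges, $M(x)$ contains its last vertex or one of its crowded vertices.} This is
clear for $i=0$. For the induction step, cut the walk at a middle vertex $y$. If $M(x)$ already
contains a crowded vertex of the walk, we are done. Otherwise $y\in M(x)$, and neither $x$ nor
$y$ is crowded. The list $M(y)$ contains the last vertex or a crowded vertex of the walk. That
vertex is within distance $\sigma$ of $x$, so it enters $M(x)$.

At the end, call $x$ \emph{heavy} if $M(x)$ contains a crowded vertex, and \emph{light}
otherwise. Every walk can be shortened to a path with fewer than $n$ edges. So the list of a
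light vertex contains every $\sigma$-narrow walk through that vertex. In $J^*$, we join each
light $x$ to all of $M(x)$. If no vertex is heavy, we are done. This covers $t=1$, since then
$|W|<k$.

For each heavy $x$ we know at least $k$ vertices of $W\cap B(x,2\sigma)$, namely the list of a
crowded member of $M(x)$. The greedy algorithm finds a set $W'\subseteq W$ that meets all these
lists and has size at most $(1+\ln n)|W|/k\le|W|/K$. Thus each heavy $x$ gets a representative
$\pi(x)\in W'$ within distance $2\sigma$. Define a graph $J'$ on $W'$ by joining $\pi(x)$ and
$\pi(y)$ whenever the heavy vertices $x$ and $y$ are adjacent in $J$ or lie in the list of one
light vertex. Its edges have length at most $6\sigma$. We apply the lemma recursively to $J'$,
with parameters $t-1$ and $6\sigma$. In $J^*$, we join two heavy vertices if their
representatives are equal, or adjacent in $(J')^*$. These edges have length at most
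$(4+6\cdot10^{t-1})\sigma\le10^t\sigma$.

Finally, take a $\sigma$-narrow walk with two heavy ends, and delete its light vertices. Two
vertices that are now consecutive are adjacent in $J$, or lie in the list of a deleted vertex.
So their representatives, with repetitions omitted, form a walk of $J'$. This walk is
$5\sigma$-narrow. Hence the ends of the original walk are equal or adjacent in $J^*$.
\end{proof}

\begin{corollary}\label{cor:list}
Under the assumptions of Lemma~\ref{lem:confine}, and within the same bounds, we can compute
for every $v\in B(a,j+\rho/2)$ a set $Y(v)$ with
\[
B(v,\rho/2)\subseteq Y(v)\subseteq B(v,\Lambda\rho).
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:shortcut} to $J$, with $t=h$ and $\sigma=8\rho$. Let $Y(v)$ consist of $v$
and its neighbors in $J^*$. A shortest path of length at most $\rho/2$ from $v$ stays in $W$,
so it is a $\sigma$-narrow walk of $J$.
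\end{proof}

\subsection{Algorithm and Analysis}

The procedure $\textsc{Reconstruct}(z,R,S)$ of Algorithm~\ref{alg:ball} receives the vertex set
$S=B(z,R)$ and finds all edges of $G[B(z,R/10)]$. The initial call is
$\textsc{Reconstruct}(z,10n,V)$, for any vertex $z$.

The procedure grows known balls around a random set $A$ of \emph{sources}. The radii are
$j_t=(1+\eta)^tj_0$, where $j_0=r/\eta$. A source $a$ is \emph{active at radius $j$} if
$\delta(z,a)+5j\le R$. In that case $B(a,5j)\subseteq S$, so the distances from $a$ to $S$
determine the vertex set of every ball around $a$ of radius at most $5j$.

\begin{algorithm}[t]
\caption{Reconstructing a Ball}\label{alg:ball}
\begin{algorithmic}[1]
\Procedure{Reconstruct}{$z,R,S$}
  \If{$R/10\le j_0$} query all pairs in $B(z,R/10)$ and \textbf{return} \EndIf
  \State $A\gets\{z\}\cup\{KL\text{ uniform samples from }S\}$;\quad $\Query(A,S)$
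  \For{$t=0,1,\ldots$, up to the first $t$ with $j_t\ge R/10$}
    \State $A_t\gets$ the sources active at radius $j_t$
    \If{$j_t\le3j_0$} query all pairs in $B(a,j_t)$, for every $a\in A_t$
    \Else{} $\textsc{Extend}(j_{t-1},A_t,S)$
    \EndIf
  \EndFor
\EndProcedure
\Procedure{Extend}{$j,A',S$}\Comment{each loop runs in parallel}
  \State let $\sigma_i=C^i\eta j$ for $0\le i\le m$ \Comment{$\sigma_m=j/4$}
  \For{$a\in A'$ and $0\le i<m$}
    \State compute the sets $Y_{a,i}(\cdot)$ of Corollary~\ref{cor:list}, with $\rho=40\sigma_i$
  \EndFor
  \For{$0\le i<m$ and every power of two $b\le|S|$}
    \State $Z_{i,b}\gets\lceil L|S|/b\rceil$ uniform samples from $S$
    \For{$x\in Z_{i,b}$}
      \If{some set $Y=Y_{a,i}(x)$ has $|Y|\le2n^{1/m}b$ and $|Y|<|S|/K$}\label{line:test}
        \State $\Query(x,Y)$ for one such $Y$, and obtain $B(x,20\sigma_i)$
        \State $\textsc{Reconstruct}(x,20\sigma_i,B(x,20\sigma_i))$
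      \EndIf
    \EndFor
  \EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

Among the balls of $G$ that are contained in $S$, we require $A$ to meet each one of size at
least $|S|/K$, and $Z_{i,b}$ to meet each one of size at least $b$. Each requirement fails with
probability at most $n^2e^{-L}$.

\begin{lemma}\label{lem:correct}
$\textsc{Reconstruct}(z,R,S)$ finds every edge of $G[B(z,R/10)]$.
\end{lemma}

\begin{proof}
We use induction on $|S|$, and assume $R/10>j_0$. We show that after iteration $t$, the graph
$G[B(a,j_t)]$ is known for every $a\in A_t$. This suffices, because the last radius lies in
$[R/10,R/5]$, where $z$ is active.

The claim is clear when $j_t\le3j_0$. Otherwise let $j=j_{t-1}>2j_0$. Since
$A_t\subseteq A_{t-1}$, we know $G[B(a,j)]$ for every $a\in A_t$. For $i<m$ we have
$r\le\eta j\le40\sigma_i\le j/4$, so Corollary~\ref{cor:list} applies. Fix $a\in A_t$ and an
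edge $\{u,v\}$ inside $B(a,j_t)$. Then $\delta(z,v)\le R-4j_t$, and so $B(v,j/4)\subseteq S$.

\emph{Case 1: $B(v,j/4)$ contains a source $a'$.} Then $\delta(z,a')\le R-15j/4$, so $a'$ is
active at every radius up to $3j/4$. Some earlier radius lies in $[j/2,3j/4]$. Both $u$ and $v$
are within distance $j/4+1\le j/2$ of $a'$. Hence the edge was found in an earlier iteration.

\emph{Case 2: $B(v,j/4)$ contains no source.} Then $|B(v,\sigma_m)|<|S|/K$. The product of the
$m$ ratios $|B(v,\sigma_{i+1})|/|B(v,\sigma_i)|$ is at most $n$, so some $i<m$ has
\[
|B(v,\sigma_{i+1})|\le n^{1/m}|B(v,\sigma_i)| .
\]
Let $b$ be the power of two with $b\le|B(v,\sigma_i)|<2b$, and take
$x\in Z_{i,b}\cap B(v,\sigma_i)$. We have
$\delta(a,x)\le j+\eta j+\sigma_i\le j+20\sigma_i$, so $Y_{a,i}(x)$ is defined. Moreover,
\[
Y_{a,i}(x)\subseteq B(x,40\Lambda\sigma_i)\subseteq B(v,\sigma_{i+1}).
\]
Hence $x$ passes the test on Line~\ref{line:test}. By induction, the subcall finds all edges
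inside $B(x,2\sigma_i)$. Since $\sigma_i\ge1$, these include $\{u,v\}$.
\end{proof}

We now count queries. A subcall has size less than $|S|/K$, so the recursion has at most $h$
levels. A call has $O(\log n)$ iterations, each with $O(\log n)$ pairs $(i,b)$. The subcalls of
one pair have total size at most $\lceil L|S|/b\rceil\cdot2n^{1/m}b\le4Ln^{1/m}|S|$. The same
bound holds for the queries that list their balls. Thus the total size grows by a factor of
$O(n^{1/m}\log^3n)$ per level. Since $m=h^2$, the sizes of all calls sum to $O^*(Kn)$.

A call has $O(KL)$ sources. For each of them, it applies Corollary~\ref{cor:list} $O(\log n)$
times, and searches exhaustively in balls of radius at most $3j_0=O(\log\log n)$. Apart from
its subcalls, it therefore uses $O^*(K^3|S|)$ queries. The total is
\[
O^*(K^4n)\le n^{1+\varepsilon}\Delta^{O(\log\log n)} .
\]

Next we count rounds. Within one iteration, all subcalls run in parallel. If $T_i$ bounds the
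number of rounds of a call at depth $i$, then $T_h=0$ and
\[
T_i=O(\log n)\cdot\big(O(\log^{h+1}n)+T_{i+1}\big).
\]
Hence $T_0=O(\log^{2h+1}n)$, and $2h+1\le8/\varepsilon+3$.

Finally, we bound the failure probability. If our bound on the number of queries exceeds $n^2$,
we query all pairs instead. Otherwise we run the algorithm, and stop it if it exceeds any of
the bounds above. The count of queries also bounds the number of sampling steps, so there are
at most $n^2$ of them. All their properties hold with probability at least $1-n^{-3}$. This
proves Theorem~\ref{thm:main}.

\begin{remark*}
Errors can be removed. We check the output by Theorem~\ref{thm:verify} with $k=h$, and query
all pairs if the output is disconnected or the check fails. This adds two rounds, and the bound
on the number of queries then holds in expectation.
\end{remark*}

\section{Proof of Theorem~\ref{thm:degree}}

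We may assume $\Delta\le\sqrt n$. We apply Lemma~\ref{lem:centers} with $s=\sqrt n$, and then
perform $\Query(A,V)$. Let $\ell(v)=\delta(A,v)$, and for $k\in\{-1,0,1\}$ let
\[
C_k(w)=\{v:\delta(w,v)\le\ell(v)+k\}.
\]
When the center selection succeeds, $|A|=\tilde O(\sqrt n)$ and $|C_{-1}(w)|\le t$ for all $w$,
where $t=\Theta(\sqrt n)$. The algorithm is correct for any nonempty $A$. We restart it
whenever it exceeds the bound proved below, which multiplies the expected cost by a constant.

Algorithm~\ref{alg:degree} keeps a set $U$ of unfinished vertices. For the current $U$, let
\[
\mu(w)=|C_0(w)\cap U|,\qquad D_k(w)=(C_k(w)\cap U)\cup C_{k-1}(w)\quad(k=0,1).
\]
For $x\in N(w)$ we have $D_0(x)\subseteq D_1(w)$. So the queries on Line~\ref{line:trial}
determine $\mu(x)$ and $D_0(x)$.

\begin{algorithm}[t]
\caption{Reconstruction for Large Degree}\label{alg:degree}
\begin{algorithmic}[1]
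\State $U\gets V\setminus A$
\While{$U\ne\emptyset$}
  \State $w^+\gets$ a maximizer of $\mu$ on $A$
  \Repeat
    \State $w\gets w^+$
    \State $\Query(w,V)$;\quad $\Query(N(w),D_1(w))$\label{line:trial}
    \State $w^+\gets$ a maximizer of $\mu$ on $N(w)$
  \Until{$\mu(w^+)\le2\mu(w)$}
  \For{$x\in N(w)$}\label{line:second}
    \State $\Query(x,B(w,2))$ and obtain $N(x)$;\quad $\Query(N(x),D_0(x))$
  \EndFor
  \For{$u\in(C_0(w)\cap U)\setminus N(w)$}\label{line:third}
    \State let $w,x,y$ be the first three vertices of a shortest path from $w$ to $u$
    \State $\Query(u,\,D_0(x)\cap C_{-1}(y))$
  \EndFor
  \State $U\gets U\setminus C_0(w)$
\EndWhile
\State \textbf{return} all pairs found at distance $1$
\end{algorithmic}
\end{algorithm}

For correctness, we maintain the following invariant: \emph{every edge $\{u,v\}$ with
$u\notin U$ and $\ell(u)\le\ell(v)$ is known.} It holds initially, by $\Query(A,V)$. Let $u$ be
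a vertex about to leave $U$. If $u\in N(w)$, we find all its neighbors. Otherwise, the vertex
$x$ can be identified because $u\in D_1(w)$, and then $y$ can be identified because
$u\in D_0(x)$. Let $v$ be a neighbor of $u$ with $\ell(v)\ge\ell(u)$. We have
\[
\delta(x,v)\le\delta(w,u)\le\ell(u)\qquad\text{and}\qquad\delta(y,v)\le\ell(u)-1 .
\]
So $v\in C_{-1}(y)$. If $\ell(v)>\ell(u)$ or $v\in U$, then also $v\in D_0(x)$, and the edge is
found. In the remaining case $\ell(v)=\ell(u)$ and $v\notin U$, so the edge was already known.

For the cost, fix an iteration of the \textbf{while} loop, and let $\mu^*$ be the number of
vertices that it removes. The first step of a shortest path shows that
\[
C_k(w)\setminus\{w\}\subseteq\bigcup_{x\in N(w)}C_{k-1}(x)\qquad(k=0,1).
\]
Hence $|D_1(w)|=O(\Delta(\mu(w^+)+t))$, where $w^+$ maximizes $\mu$ on $N(w)$. The value
$\mu(w)$ more than doubles between passes of the \textbf{repeat} loop, and it ends at $\mu^*$.
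So there are $O(\log n)$ passes, and their values $\mu(w^+)$ sum to at most $4\mu^*$. These
passes cost $O((n+\Delta^2t)\log n+\Delta^2\mu^*)$ queries.

By the stopping rule, $|D_0(x)|\le2\mu^*+t$ for every $x\in N(w)$. So the loop on
Line~\ref{line:second} costs $O(\Delta^3+\Delta^2(\mu^*+t))$ queries. The loop on
Line~\ref{line:third} costs at most $t\mu^*$. Since $\Delta=O(t)$, the whole iteration costs
\[
O\big((\Delta^2+t)\mu^*+(n+\Delta^2t)\log n\big).
\]
The values $\mu^*$ sum to at most $n$. The sets $C_0(a)$ for $a\in A$ cover $V$, so
$\mu^*\ge|U|/|A|$, and there are $O(|A|\log n)=\tilde O(\sqrt n)$ iterations. The total is
$\tilde O(n^{3/2}+\Delta^2n)$, which proves Theorem~\ref{thm:degree}.

\section{Proof of Theorem~\ref{thm:verify}}

We follow the recursive scheme of~\cite{KMZ15}, with greedily chosen balls in place of Voronoi
cells. In this section, balls and distances refer to $\hat G$. We choose a set of queries such
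that each pair $\{u,v\}$ is either queried or \emph{separated}. The latter means that $(w,u)$
and $(w,v)$ are queried for some $w$ whose distances to $u$ and $v$ differ by at least $2$.
Suppose that all answers agree with $\hat G$. Then a separated pair is an edge of neither
graph, and so $G=\hat G$.

Let $K=(\Delta+1)^2n^{1/k}$. We treat the pairs inside a set $U$ as follows, starting with
$U=V$. If $|U|\le K$, we query all of them. Otherwise let $t=|U|/K>1$ and $U'=U$. We repeat
these steps while $|U'|>t$.
\begin{enumerate}
\item Take the smallest integer $d$ such that some ball of radius $d$ contains more than $t$
vertices of $U'$. Choose $w$ to maximize $M=|B(w,d)\cap U'|$.
\item Add $\Query(w,U')$, and recurse on $P=B(w,d+1)\cap U'$.
\item Delete $B(w,d)$ from $U'$.
\end{enumerate}
At the end, we recurse on what remains of $U'$. When the first vertex of a pair is deleted, the
pair lies in $P$ or is separated by $w$. So every pair is treated.

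For $i\ge1$, a ball of radius $i$ is a union of at most $\Delta+1$ balls of radius $i-1$. Here
$d\ge1$, because $t>1$. The minimality of $d$ gives $M\le(\Delta+1)t$, and the maximality of
$M$ gives $|P|\le(\Delta+1)M$. Thus each subproblem has size at most $|U|/n^{1/k}$, and their
total size is at most $(\Delta+1)|U|$. There are fewer than $K$ repetitions, so the set $U$
itself costs at most $K|U|$ queries. The recursion has depth at most $k$, and the total is
\[
\sum_{i=0}^k(\Delta+1)^iKn=O\big((\Delta+1)^{k+2}n^{1+1/k}\big).
\]
Taking $k=\big\lceil\sqrt{\log n/\log(\Delta+1)}\,\big\rceil$ completes the proof.

\section{Lower Bound}

We prove Theorem~\ref{thm:lower}. Let $D=\lfloor\Delta/2\rfloor\ge2$. Let $Q$ be the graph on
$\{1,\ldots,D\}^2$ in which two distinct vertices are adjacent when they agree in a coordinate.
It has degree $2D-2\le\Delta-2$ and diameter $2$. Take $\lfloor n/D^2\rfloor$ copies of $Q$,
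and choose a root in each. Form $\hat G$ by joining the roots and the leftover vertices in a
path.

Let $\mathcal F$ be the set of non-adjacent pairs that lie in one copy and avoid its root. Each
copy contributes $(D^2/2-1)(D-1)^2$ pairs, so $|\mathcal F|=\Omega(\Delta^2n)$. For
$e\in\mathcal F$, the graph $\hat G+e$ has maximum degree at most $\Delta$. Adding $e$ changes
only the distance between its two ends. Indeed, every other pair in that copy keeps its
distance of $1$ or $2$, and every path leaving the copy passes through its root. So either
oracle for $\hat G+e$ can answer every query other than $e$ exactly as for $\hat G$.

An algorithm with success probability $2/3$ distinguishes $\hat G$ from $\hat G+e$. When run on
$\hat G$, it must therefore query $e$ with probability at least $1/3$. Summing over
$e\in\mathcal F$, its expected number of queries is at least
$|\mathcal F|/3=\Omega(\Delta^2n)$.

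\end{document}
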